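# Long prime-free intervals from parity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The irreducible polynomials of degree $n$ over $\mathbb F_q$ have mean spacing about $n$, and Cramér's model predicts maximal gaps of order $n^2$. We prove that gaps of size $\gg n^2$ occur in every large degree when $q$ is even. In odd characteristic $p$ we obtain gaps of size $\gg(n/\log n)^{p/(p-1)}$. For even $q\ge512$ the gaps exceed the maximum that the model predicts. A second parity argument applies to the integers. It shows that every large $N$ is a sum of three integers at distance at least $\log N(\log\log N)^{3/2-o(1)}$ from the primes. It also gives runs of this length of composite values of polynomials such as $T^3-2$.

## 1. Introduction

Write $\log_k$ for the $k$-fold iterated logarithm, and $G(X)$ for the largest gap between consecutive primes up to $X$. Cramér [Cr] conjectured that $G(X)$ has order $(\log X)^2$. The best known lower bound is
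$$G(X)\gg \frac{\log X\,(\log_2X)^2\log_4X}{(\log_3X)^2},$$
proved in [O] and improving on [FGKMT]. Erdős asked for a lower bound $(\log X)^{1+c}$ with $c>0$ (see [Bl]), and this remains open.

### Polynomials over a finite field

Our main theorem answers Erdős's question in $\mathbb F_q[t]$ for every $q$. In characteristic 2 it reaches Cramér's order of magnitude.

An *interval of degree $n$ and size $q^m$* is a set $\{F+g:\deg g<m\}$, where $F\in\mathbb F_q[t]$ is monic of degree $n\ge m$. Let $G_q(n)$ be the largest size of such an interval containing no irreducible polynomial. The degree $n$ plays the role of $\log X$.

In Cramér's model each monic polynomial of degree $n$ is prime independently with probability $1/n$. An interval of size $y$ is then prime-free with probability at most $e^{-y/n}$, so the model predicts
$$G_q(n)\le(1+o(1))\,n^2\log q. \tag{1}$$

The constructions used over $\mathbb Z$ correspond to bounds of the form $n(\log n)^{O(1)}$. Prime-free intervals with $q$ or $q^2$ elements appear in [BBR]. I know of no earlier bound $G_q(n)\ge n^{1+c}$ for any fixed $q$.

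**Theorem 1.** *Let $q$ be a power of the prime $p$, and put*
$$E(n)=\begin{cases}n^2,&p=2,\\ (n/\log n)^{p/(p-1)},&p\text{ odd}.\end{cases}$$
*Then $G_q(n)\gg_q E(n)$ for all sufficiently large $n$. If $p=2$, then moreover*
$$\limsup_{n\to\infty}\frac{G_q(n)}{n^2}\ \ge\ \frac{(q-1)^2}{64\,q}. \tag{2}$$

Thus (1) is false for every even $q\ge512$, even after inserting Granville's correction factor $2e^{-\gamma}$ [Gr]. No absolute constant factor repairs it for all $q$.

The intervals are explicit. Let $q$ be even, $d\ge1$, $r>8$ and $r\equiv2d+2\pmod 8$. We show that
$$t^r\prod_{i=1}^d\bigl(t^{q^i}-t\bigr)^8+h\quad\text{is reducible for every monic $h$ of degree }2d+1. \tag{3}$$

Granville and Pomerance [GP] conjectured that every modulus $k$ has a reduced class whose least prime is $\gg\varphi(k)\log^2k$. In characteristic 2, the next result is the analogous statement for the moduli $t^k$.

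**Theorem 2.** *For every large $k$ there is a reduced residue class modulo $t^k$ in which every irreducible polynomial $P$ satisfies $q^{\deg P}\gg_q q^kE(k)$.*

### Integers

Let $D(n)$ be the distance from $n$ to the nearest prime. Gabdullin [Ga] and Radomskii [R1] proved that every large $N$ equals $n_1+n_2$ with $D(n_i)\ge\log N(\log_2N)^\delta$, for a small $\delta>0$. Radomskii's extension [R3, Lemma 3.1] of the method of [O] yields $D(n_i)\gg\log N\log_2N$ for two, and hence three, summands.

For runs of composite values of an irreducible polynomial, the known length was $\log X(\log_2X)^\delta$ by [FKMPT] and [FG]. The current record is a constant times $\log X\log_2X$ [R2].

We raise the exponent of $\log_2$ from $1$ to $3/2-o(1)$ for three summands and for a class of polynomials. Put
$$\mathcal L(X)=\frac{\log X\,(\log_2X)^{3/2}}{(\log_3X)^{1/2}}.$$

**Theorem 3.** *Every large integer $N$ is a sum of three positive integers $n_1,n_2,n_3$ with $D(n_i)\gg\mathcal L(N)$.*

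**Theorem 4.** *Let $\Phi\in\mathbb Z[T]$ be irreducible over $\mathbb Q$, with positive leading coefficient. Suppose there is a real non-principal Dirichlet character $\chi$ such that $\Phi$ has a root modulo all but finitely many primes $p$ with $\chi(p)=-1$. Then for large $X$, the interval $(X/2,X]$ contains $\gg_\Phi\mathcal L(X)$ consecutive integers $n$ with $\Phi(n)$ composite.*

Theorem 4 applies to every irreducible cubic whose discriminant is not a square, by Stickelberger's theorem. It also applies to irreducible $T^r-a$ with $r$ an odd prime, taking $\chi$ to be the Legendre symbol modulo $r$.

We do not improve the lower bound for $G(X)$, or the bound $\log N\log_2N$ for two summands.

### Method and credit

Suppose $f$ is divisible by all primes up to $\sqrt y$. Then $f+h$ is composite for all composite $h\le y$, and only the prime values of $h$ remain. In $\mathbb F_q[t]$ we dispose of all of these at once, by choosing $f$ so that
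$$\mu(f+h)=-\mu(h).$$
For prime $h$, the polynomial $f+h$ then has an even number of prime factors.

The rigidity of the Möbius function $\mu$ on polynomials with a fixed derivative goes back to Swan [Sw]. It was developed by Conrad, Conrad and Gross [CCG] and by Sawin and Shusterman [SS]. The new points are the sign reversal across a whole interval, the small degree of an $f$ achieving it, and its combination with the sieve of Eratosthenes.

Theorems 3 and 4 use an idea of Richards [Ri]: an integer $s$ with $\chi(s)=-1$ has a prime factor with $\chi(p)=-1$. This lets half of the primes do almost the work of all of them, and leaves the other half free for further sieving. We finish with the short-translate method of [O], for which we include a proof.

## 2. Reversing the Möbius function

In Sections 2 and 3, $p$ is the characteristic of $\mathbb F_q$, and
$$e=p\quad(p\text{ odd}),\qquad e=8\quad(p=2).$$
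Note that $e\mid4p$. Let $\mathcal O$ be the ring of integers of the unramified extension of $\mathbb Q_p$ with residue field $\mathbb F_q$. By Hensel's lemma, every element of $1+e\mathcal O$ is a square.

We use the following classical result.

**Stickelberger–Swan theorem** [Sw]. *Let $U\in\mathcal O[t]$ be monic. Suppose its reduction modulo $p$ is squarefree, with $\omega$ irreducible factors. Then $\omega\equiv\deg U\pmod2$ if and only if $\operatorname{disc}U$ is a square in $\mathcal O$.*

For monic $U\in\mathcal O[t]$ of degree $u$, put $\operatorname{Res}(U,V)=\prod_{U(\alpha)=0}V(\alpha)$. This is the determinant of multiplication by $V$ on $\mathcal O[t]/(U)$. It is therefore multiplicative in $V$, and its class modulo $e$ depends only on $V$ modulo the ideal $(U,e)$. We also have
$$\operatorname{Res}(U,t)=(-1)^uU(0),\qquad \operatorname{disc}U=(-1)^{\binom u2}\operatorname{Res}(U,U').$$
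If $V$ is monic of degree $v$, then $\operatorname{Res}(U,V)=(-1)^{uv}\operatorname{Res}(V,U)$.

For a monic polynomial $h=\sum h_it^i$ of degree $m$, define
$$W_h=(m+1)h-th'=\sum_{i=0}^m(m+1-i)h_it^i. \tag{4}$$
This is again monic of degree $m$.

**Proposition 5.** *Let $h\in\mathbb F_q[t]$ be monic of degree $m\ge1$, with $h(0)\ne0$. Let $S\in\mathbb F_q[t]$ be monic with $W_h\mid S^2$. Let $f=t^rS^e$, where $r\ge1$ and $\deg f\equiv m+1\pmod{4p}$. Then*
$$\mu(f+h)=-\mu(h).$$

*Proof.* Lift $h$ and $S$ to monic polynomials over $\mathcal O$, keeping their names. Define $f=t^rS^e$, $F=f+h$ and $W=W_h$ over $\mathcal O$. Put $n=\deg f$. Since $n>2\deg S\ge m$, the polynomial $F$ is monic of degree $n$. Its constant term $F(0)=h(0)$ is a unit.

By hypothesis $S^2\in(W,p)$. If $p=2$, cubing gives $S^6\in(W,8)$. So in every case $f\in(W,e)$, and hence
$$\operatorname{Res}(W,F)\equiv\operatorname{Res}(W,h)\pmod e. \tag{5}$$

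Next, $r\equiv n\equiv m+1\pmod e$, so $tf'\equiv(m+1)f\pmod e$. Therefore
$$tF'\equiv(m+1)F-W\pmod e,\qquad th'=(m+1)h-W.$$
Apply $\operatorname{Res}(F,\cdot)$ to the first relation and $\operatorname{Res}(h,\cdot)$ to the second. After cancelling the signs $(-1)^n$ and $(-1)^m$ respectively, we get
$$F(0)\operatorname{Res}(F,F')\equiv\operatorname{Res}(F,W)=(-1)^{mn}\operatorname{Res}(W,F)\pmod e,$$
$$h(0)\operatorname{Res}(h,h')=\operatorname{Res}(h,W)=(-1)^{m}\operatorname{Res}(W,h).$$
Since $mn$ is even, (5) gives
$$\operatorname{Res}(F,F')\equiv(-1)^m\operatorname{Res}(h,h')\pmod e.$$
As $n\equiv m+1\pmod4$, we have $\binom n2\equiv\binom m2+m\pmod2$. Hence
$$\operatorname{disc}F\equiv\operatorname{disc}h\pmod e.$$

If these discriminants are non-units, neither reduction is squarefree, and both Möbius values vanish. Otherwise their ratio lies in $1+e\mathcal O$ and is a square. The degrees of $F$ and $h$ have opposite parity. By the Stickelberger–Swan theorem, the numbers of irreducible factors of their reductions also have opposite parity. ∎

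## 3. Proofs of Theorems 1 and 2

Let $m\ge2$. Call a monic $S\in\mathbb F_q[t]$ *$m$-saturated* if

- every irreducible polynomial of degree at most $m/2$ divides $S$, and
- $W_h\mid S^2$ for every monic $h$ of degree $m$.

By (4), $W_{th}=tW_h$. So the second condition then holds for all monic $h$ of degree at most $m$. Monic multiples of an $m$-saturated polynomial are $m$-saturated.

**Proposition 6.** *Let $S$ be $m$-saturated and $1\le j\le m$. Let $f=t^rS^e$, where $r\ge1$ and $\deg f\equiv j+1\pmod{4p}$. Then $f+h$ is reducible for every monic $h$ of degree $j$.*

*Proof.* We have $\deg f>2\deg S\ge m$. If $h$ is reducible, it has an irreducible factor of degree at most $m/2$. This factor divides $f$, so it is a proper divisor of $f+h$. If $h=t$, then $t$ is a proper divisor of $f+h$.

In the remaining case $h$ is irreducible and $h(0)\ne0$. Proposition 5 gives $\mu(f+h)=+1$, so $f+h$ is reducible. ∎

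Saturated polynomials of small degree exist because the map $h\mapsto W_h$ has a small image.

**Lemma 7.** *There is an $m$-saturated polynomial $S_m$ whose irreducible factors have degree at most $m$, and which satisfies*
$$\deg S_m\ll_q\begin{cases}q^{m/2},&p=2,\\ m\,q^{m(1-1/p)},&p\text{ odd}.\end{cases}$$

*Proof.* Put $d=\lfloor m/2\rfloor$ and $L_d=\prod_{i=1}^d(t^{q^i}-t)$. Then
$$\deg L_d<\frac{q^{d+1}}{q-1}. \tag{6}$$
An irreducible polynomial of degree $j$ divides $L_d$ exactly $\lfloor d/j\rfloor$ times. So every nonzero polynomial of degree at most $d$ divides $L_d$.

Suppose $p=2$. By (4), $W_h$ contains only monomials $t^i$ with $i\equiv m\pmod2$. Every element of $\mathbb F_q$ is a square, so $W_h$ equals $B^2$ or $tB^2$ with $\deg B=d$. Thus we may take $S_m=tL_d$.

Suppose $p$ is odd. The coefficient of $t^i$ in $W_h$ vanishes whenever $p\mid m+1-i$. This happens for $\lfloor(m+1)/p\rfloor$ indices $0\le i<m$. So $W_h$ takes at most $q^{m-\lfloor(m+1)/p\rfloor}$ values as $h$ ranges over monic polynomials of degree $m$. Let $S_m$ be $L_d$ times the product of these distinct values. ∎

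**Choice of $m$.** Fix a small $c=c(q)>0$ and let $n$ be large. In any prescribed class modulo $4p$, take the largest $m$ with $q^m\le cE(n)$. Then $m\ll\log n$, and Lemma 7 gives $\deg S_m\ll_q c^{1/2}n$. If $c$ is small enough, it follows that
$$e(\deg S_m+m+1)\le n/2,\qquad q^m\gg_qE(n). \tag{7}$$

*Proof of Theorem 1.* Choose $m\equiv n-1\pmod{4p}$ satisfying (7), and put
$$f=t^{\,n-e\deg S_m}S_m^e.$$
By Proposition 6, the interval $\{f+t^m+g:\deg g<m\}$ contains no irreducible polynomial. It has degree $n$ and size $q^m\gg_qE(n)$.

For $p=2$, taking $m=2d+1$ and $S=tL_d$ in Proposition 6 gives (3). We may choose $9\le r\le16$ there. By (6), $G_q(n)\ge q^{2d+1}$ for some $n\le8q^{d+1}/(q-1)+16$. Letting $d\to\infty$ proves (2). ∎

*Proof of Theorem 2.* Choose $m$ satisfying (7) with $n=k$. Choose $k_0\equiv1\pmod{4p}$ with $k-4p\le k_0<k$, and put $r=k_0-e(\deg S_m+m+1)\ge1$.

Let $P_0$ be irreducible of degree $m+1$. It is coprime to $tS_m$, and the $e$-th power map is bijective modulo $P_0$. So there is a monic $T$ of degree $m+1$ such that
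$$f_0:=t^r(S_mT)^e\equiv-1\pmod{P_0}.$$
The polynomial $f_0$ has degree $k_0$. Its reversal $f_0^*=t^{k_0}f_0(1/t)$ has constant term 1 and degree less than $k_0$.

Consider the reduced class of $f_0^*+t^{k_0}$ modulo $t^k$. Every member has the form $A=f_0^*+t^{k_0}g$ with $g(0)=1$. Put $j=\deg g$. The reversal of $A$ is $t^jf_0+h$, where $h=t^jg(1/t)$ is monic of degree $j$. Since $A(0)\ne0$, the polynomial $A$ is irreducible if and only if its reversal is.

If $j=0$, the reversal has the proper divisor $P_0$. If $1\le j\le m$, it is reducible by Proposition 6. So every irreducible member of the class has degree greater than $k_0+m$, and (7) completes the proof. ∎

## 4. Two lemmas over the integers

From now on $p$ runs over the rational primes, $x$ is large, and $L=\log x$.

**Lemma 8.** *Fix a real non-principal character $\chi$, and let $x\le Y\le xL^2$. Let $\mathcal S$ be the set of positive integers $s\le Y$ with $\chi(s)=-1$ that have no prime factor $p\le x$ with $\chi(p)=-1$.*

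*(a) We have $|\mathcal S|\ll Y(\log L)^{1/2}/L$.*

*(b) For each $p\le x$ with $\chi(p)=1$, let $r_p$ be a residue modulo $p$. Suppose that $\sum_{p:\,r_p\equiv0}1/p\le1$. Then the number of $s\in\mathcal S$ lying in none of the classes $r_p$ is $\ll Y(\log L)^{1/2}/L^{3/2}$.*

*Proof.* Every $s\in\mathcal S$ has a prime factor $\pi$ with $\chi(\pi)=-1$, and necessarily $\pi>x$. So $s=m\pi$ with $m\le L^2$, and every prime factor $p$ of $m$ has $\chi(p)=1$. Mertens' theorem in progressions gives
$$\sum_{p\le v,\ \chi(p)=1}\frac1p=\tfrac12\log\log v+O(1).$$
Hence $\sum_m1/\varphi(m)\ll(\log L)^{1/2}$, the sum being over such $m$. For each $m$ there are $O(Y/(mL))$ choices of $\pi$. This proves (a).

For (b), fix $m$. The prime $\pi\le Y/m$ avoids the class 0 modulo every $p\le x^{1/3}$. It also avoids the distinct class $r_pm^{-1}$ whenever $\chi(p)=1$ and $p\nmid mr_p$. By Brun's upper bound sieve, the number of choices of $\pi$ is
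$$\ll\frac Ym\prod_{p\le x^{1/3}}\Bigl(1-\frac1p\Bigr)\prod_{\substack{p\le x^{1/3},\ \chi(p)=1\\ p\nmid mr_p}}\Bigl(1-\frac1p\Bigr)\ll\frac{Y}{\varphi(m)L^{3/2}}.$$
Summing over $m$ proves (b). ∎

The next lemma and its weights come from [O], in the forms developed in [R2] and [R3].

**Lemma 9.** *Fix $\alpha\ge6$ and a bounded function $\rho$ from the primes to the non-negative integers such that*
$$\sum_{p\le v}\frac{\rho(p)\log p}{p}=\log v+O(1). \tag{8}$$
*There is $\eta\in(0,1)$ such that the following holds for large $x$.*

*Let $\mathcal P$ consist of the primes in $(x^\alpha,\exp\sqrt x\,]$ with $\rho(p)>0$, with at most $x^4$ of them deleted. Let $k\le\eta x$. For $p\in\mathcal P$, let $I_{p,1},\dots,I_{p,k}$ be disjoint subsets of $\mathbb Z/p\mathbb Z$, each of size $\rho(p)$. Then there is an integer $1\le u\le\exp x$ such that, for every $i\le k$, we have $u\bmod p\in I_{p,i}$ for some $p\in\mathcal P$.*

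*Proof.* **Coefficients.** Put $\beta=x^{-1/2}$. Let $d$ range over squarefree products of primes in $\mathcal P$, and put $g(d)=\prod_{p\mid d}\rho(p)/(p-\rho(p))$. Define
$$B=\sum_{d>1}\frac{g(d)}{\log d}=\int_0^\infty\Bigl(\prod_{p\in\mathcal P}(1+g(p)p^{-\tau})-1\Bigr)d\tau.$$
For $\beta\le\tau\le L^{-2}$, partial summation from (8) shows that the logarithm of the product is at least
$$\sum_{p\in\mathcal P,\ \log p\le1/\tau}\frac{\rho(p)}p(1-\tau\log p)-O(1)=\log\frac1{\tau L}-O(1).$$
Integrating over this range gives $B\gg1$. In the same way, (8) gives $\sum_dg(d)d^\beta\ll1/(\beta L)$.

Put $a(1)=1$, and $a(d)=-1/(B\log d)$ for $d>1$. Then $|a(d)|\le1$, and $|a(d)|$ decreases as $d$ increases. Hence
$$\sum_da(d)g(d)=0,\qquad\sum_{d>1}|a(d)|g(d)=1,\qquad\sum_{d:\,p\mid d}|a(d)|g(d)\le2g(p). \tag{9}$$
Splitting the sum at $\log d=1/\beta$ gives
$$\sum_{d>1}|a(d)|g(d)d^\beta\le3+\frac\beta B\sum_dg(d)d^\beta\ll1. \tag{10}$$
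Since $d^\beta-1\le\beta d^\beta\log d$, there is a constant $C\ge1$ with
$$\sum_da(d)^2g(d)(d^\beta-1)\le C\beta. \tag{11}$$
Take $\eta=1/(20C)$.

**Truncation.** Let $\mathbf d=(d_1,\dots,d_k)$ range over pairwise coprime tuples. Write
$$|\mathbf d|=\prod_i d_i,\quad a(\mathbf d)=\prod_i a(d_i),\quad w(\mathbf d)=a(\mathbf d)^2g(|\mathbf d|),\quad Z=\sum_{\mathbf d}w(\mathbf d)\ge1.$$
When the other coordinates are fixed, the sum of $a(d_i)^2g(d_i)$ over the allowed $d_i$ is at least 1. By (11), inserting $d_i^\beta$ multiplies this sum by at most $1+C\beta$. Treating each coordinate in turn gives
$$\sum_{\mathbf d} w(\mathbf d)|\mathbf d|^\beta\le(1+C\beta)^kZ\le Z\exp(\sqrt x/20).$$
With $\Delta=\exp(x/5)$, it follows that
$$\sum_{|\mathbf d|>\sqrt\Delta}w(\mathbf d)\le Z\exp(-\sqrt x/20). \tag{12}$$

**Orthogonality.** Let $\psi_{p,i}(u)$ equal $-1$ if $u\bmod p\in I_{p,i}$, and $g(p)$ otherwise. Put $\psi_{\mathbf d}=\prod_i\prod_{p\mid d_i}\psi_{p,i}$. Let $\mathbb E$ denote the average over integers $1\le u\le\exp x$. We claim that for real numbers $|c_{\mathbf d}|\le1$,
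$$\mathbb E\Bigl(\sum_{|\mathbf d|\le\Delta}c_{\mathbf d}\psi_{\mathbf d}\Bigr)^2=(1+o(1))\sum_{|\mathbf d|\le\Delta}c_{\mathbf d}^2\,g(|\mathbf d|)+O(\Delta^{-2/3}). \tag{13}$$

There are at most $k^{\omega(m)}\le m^{1/6}$ tuples with product $m$, where $\omega(m)$ counts prime factors. So the sum has at most $\Delta^{7/6}$ terms. Each product $\psi_{\mathbf d}\psi_{\mathbf d'}$ is bounded by 1 and has period at most $\Delta^2$. Replacing $\mathbb E$ by the mean over a full period therefore costs $O(\Delta^{7/3+2-5})=O(\Delta^{-2/3})$.

Over a full period, the residues modulo different primes are independent. The means of $\psi_{p,i}$, $\psi_{p,i}^2$ and $\psi_{p,i}\psi_{p,j}$ for $i\ne j$ are $0$, $g(p)$ and $-g(p)^2$ respectively. So tuples with different products are orthogonal.

The Gram matrix of the tuples with product $m$ is a tensor product over $p\mid m$ of $k\times k$ matrices. The matrix at $p$ has $g(p)$ on the diagonal and $-g(p)^2$ elsewhere. The eigenvalues of the tensor product are therefore
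$$g(m)\prod_{p\mid m}\bigl(1+O(kg(p))\bigr)=g(m)\bigl(1+O(x^{-4})\bigr).$$
This proves (13).

**Conclusion.** Put $R=\sum_{|\mathbf d|\le\Delta}a(\mathbf d)\psi_{\mathbf d}$. By (12) and (13), $\mathbb ER^2=(1+o(1))Z$.

Suppose that, for a given $i$, the integer $u$ lies in none of the sets $I_{p,i}$. Then $\psi_{p,i}(u)=g(p)$ for all $p$. Summing over $d_i$ first gives $R(u)=R_i(u)$, where
$$R_i=\sum_{\substack{|\mathbf d|\le\Delta\\ d_i=1}}a(\mathbf d)\kappa(|\mathbf d|)\psi_{\mathbf d},\qquad\kappa(m)=\sum_{\substack{d\le\Delta/m\\ (d,m)=1}}a(d)g(d).$$
By (9), $0\le\kappa(m)\le1$ for $m\le\Delta$. For $m\le\sqrt\Delta$, (9) and (10) give
$$\kappa(m)\le\sum_{d>\sqrt\Delta}|a(d)|g(d)+2\sum_{p\mid m}g(p)\ll x^{-5}.$$
So (12) and (13) give $\mathbb ER_i^2\ll x^{-10}Z$.

If the lemma failed, then $R(u)^2\le\sum_iR_i(u)^2$ for every $1\le u\le\exp x$. Averaging would give $Z\ll x^{-9}Z$, which is false for large $x$. ∎

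## 5. Proofs of Theorems 3 and 4

In both proofs $c>0$ is a small constant, and
$$y=\lfloor c\,xL^{3/2}(\log L)^{-1/2}\rfloor.$$

*Proof of Theorem 3.* Put $x=\frac13\log N$ and $Q=\prod_{2<p\le x}p$. Then $y\asymp\mathcal L(N)$ and $Q\exp x=N^{2/3+o(1)}$.

Let $\chi_1,\chi_2,\chi_3$ be the non-principal characters modulo 8. Choose $a_i\in\{3,5,7\}$ with $\chi_i(a_i)=-1$. For an integer $v\in[3y,6y]$, put
$$M=8(N-v)-a_1-a_2-a_3.$$
The mean over $v$ of $\sum_{p\mid(M,Q)}1/p$ is at most $\sum_{p\mid Q}(p^{-2}+(3yp)^{-1})<1$. Fix $v$ for which this sum is at most 1.

For each $p\mid Q$, choose residues $r_{p,1},r_{p,2},r_{p,3}$ with sum $M$ modulo $p$, as follows.

- If $p\equiv1\pmod8$, take all three nonzero.
- Otherwise exactly one index $i$ has $\chi_i(p)=1$. Take $r_{p,i}=M$ for that index, and take the other two residues to be zero.

Thus $r_{p,i}\equiv0$ when $\chi_i(p)=-1$. Also $r_{p,i}\not\equiv0$ when $\chi_i(p)=1$ and $p\nmid M$.

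By the Chinese remainder theorem, choose integers $b_1\in[N/5,N/5+Q]$ and $b_2\in[N/4,N/4+Q]$ such that
$$8b_i\equiv a_i+r_{p,i}\pmod p\qquad\text{for all }p\mid Q.$$
Then $b_3=N-v-b_1-b_2$ satisfies the same congruences with $i=3$. Hence $p\mid b_i+j$ if and only if $8j+a_i\equiv-r_{p,i}\pmod p$.

Let $J_i=\{0\le j\le3y:(b_i+j,Q)=1\}$. Apply Lemma 8(b) to $\chi_i$, with $s=8j+a_i$ and $Y=24y+7$. This gives $|J_i|\ll cx$, with an absolute implied constant. Choose $c$ so that $|J_1|+|J_2|+|J_3|\le\eta x$, where $\eta$ comes from Lemma 9 with $\rho=1$ and $\alpha=6$.

Consider the integers
$$-2(b_1+j)\ \ (j\in J_1),\qquad-2(b_2+j)\ \ (j\in J_2),\qquad b_3+j\ \ (j\in J_3).$$
They are distinct and lie in $[-N,N]$. So at most $x^4$ primes divide a difference of two of them, and we delete these primes from $\mathcal P$. To each integer $w$ in the list, attach the class $\{u:2Qu\equiv w\pmod p\}$. For each $p\in\mathcal P$ these classes are distinct.

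Take $u$ from Lemma 9, and put
$$z_1=b_1+Qu,\qquad z_2=b_2+Qu,\qquad z_3=b_3-2Qu.$$
Each $z_i+j$ with $0\le j\le3y$ is divisible by a prime dividing $Q$ or lying in $\mathcal P$. It is at least $N/5$, so it is composite.

Finally, write $v=v_1+v_2+v_3$ with integers $v_i\in[y,2y]$. The numbers $n_i=z_i+v_i$ have sum $N$ and satisfy $D(n_i)>y$. ∎

*Proof of Theorem 4.* Put $x=\frac13\log X$ and $Q=\prod_{p\le x}p$. Enlarge the modulus $b$ of $\chi$ so that it is divisible by the exceptional primes and by the leading coefficient of $\Phi$. For $p\nmid b$, let $\rho(p)$ be the number of roots of $\Phi$ modulo $p$. For $p\mid b$, put $\rho(p)=0$.

Let $K$ be the field generated by a root of $\Phi$. Landau's prime ideal theorem for $K$ gives (8). Let $K'$ be the compositum of $K$ and the quadratic field attached to $\chi$. For all but finitely many $p$, the number of degree-one primes of $K'$ above $p$ is at most $2\rho(p)$, and it is zero unless $\chi(p)=1$. The prime ideal theorem for $K'$ therefore gives
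$$\sum_{p\le x,\ \chi(p)=1}\frac{\rho(p)}p\ge\tfrac12\log L-O(1). \tag{14}$$

We now choose a class $z$ modulo $Q$. Fix $1\le a\le b$ with $\chi(a)=-1$. For each $p\le x$ with $\chi(p)=-1$, take a root $\theta_p$ of $\Phi$ modulo $p$, and require
$$b(z-\theta_p)\equiv a\pmod p.$$
Then $p\mid bj+a$ implies $p\mid\Phi(z+j)$. By Lemma 8(a), only $O(y(\log L)^{1/2}/L)$ values $j\in[1,y]$ remain for which no such prime divides $\Phi(z+j)$.

Next treat the primes $p\le x$ with $\chi(p)=1$ in turn. By averaging, some choice of $z\bmod p$ makes $p\mid\Phi(z+j)$ for at least a proportion $\rho(p)/p$ of the remaining $j$. By (14), the final set $J$ of remaining values has $|J|\ll_\Phi cx$. Choose $z$ arbitrarily modulo the primes dividing $b$, and take the representative $z\in(X/2,X/2+Q]$.

Put $\alpha=2(\deg\Phi)^2+6$. For $0<|j|\le y$, the resultant of $\Phi(T)$ and $\Phi(T+j)$ is a nonzero integer, because $\Phi$ is irreducible. Its absolute value is $O_\Phi(y^{(\deg\Phi)^2})$, which is less than $x^\alpha$. So for $p>x^\alpha$ the sets
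$$I_{p,j}=\{u\bmod p:\ p\mid\Phi(z+Qu+j)\}\qquad(j\in J)$$
are disjoint, and each has $\rho(p)$ elements.

If $c$ is small enough, Lemma 9 gives $1\le u\le\exp x$ such that every $\Phi(z+Qu+j)$ with $1\le j\le y$ has a prime factor at most $\exp\sqrt x$. The arguments $z+Qu+j$ lie in $(X/2,X]$, and the values are $\gg X$. These $y\asymp\mathcal L(X)$ values are therefore composite. ∎
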